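\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbf C}
\newcommand{\OO}{\mathcal O}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\End}{\operatorname{End}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Clemens' conjecture up to degree eighteen}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the strong form of Clemens' conjecture for rational curves of
degree at most 18 on a general quintic threefold. It was known up to
degree 11. It follows that the mirror formula gives the actual number of
rational curves in these degrees, multiples of five excepted. The proof
transfers the problem from quintic to quartic threefolds. We also
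determine the rational curves, of any degree, that lie in a hyperplane
section of a very general quintic.
\end{abstract}

\section{Introduction}

An intersection number on a parameter space answers an enumerative
question only when the objects being counted are finite in number and
occur with known multiplicities. Ellingsrud and Str{\o}mme \cite{ES} used
Bott's formula to count twisted cubics on Calabi--Yau complete
intersections, and so tested the predictions of mirror symmetry. In
degree three, Bertini's theorem guarantees that the Chern number they
computed is a number of distinct smooth curves.

The predictions of \cite{CDGP} for the quintic threefold have since been
proved in all degrees, as statements about Gromov--Witten invariants
\cite{Gi,LLY}. But the Bertini argument fails in high degree, and it is
not known in general that these invariants count curves. What is missing
is Clemens' conjecture \cite{Cl1}. It asserts that a very general quintic
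contains finitely many rational curves of each degree. In its strong form
it says further that they are disjoint and smooth, with normal bundle
$\OO(-1)^2$. The six-nodal plane quintics found by Vainsencher \cite{Va}
are the one known exception to smoothness.

We approach the conjecture through quartic threefolds. A curve of degree
at most 18 that violates it turns out to lie on a quartic. A dimension
count then shows that there are so many such curves that they include the
general rational curve on a general quartic. That curve is well behaved,
and this is a contradiction. The advantage of quartics is that they are
Fano, so that families of too large a dimension can be detected by
adjunction.

\subsection{Main results}
We work over $\CC$. A \emph{rational curve} is an integral curve of
geometric genus zero.

\begin{thm}\label{main}
Let $X\subset\PP^4$ be a general quintic threefold.
\begin{enumerate}
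\item There are finitely many rational curves of degree at most $18$ on
$X$. Apart from the six-nodal plane quintics, they are smooth and have
normal bundle $\OO(-1)\oplus\OO(-1)$.
\item Two distinct rational curves on $X$ whose degrees add up to at most
$18$ are disjoint.
\item For $e\le17$, monodromy acts transitively on the smooth rational
curves of degree $e$ on $X$.
\end{enumerate}
\end{thm}

For smooth curves, finiteness and the statement on normal bundles were
proved by Katz \cite{Ka} up to degree 7, and by Nijsse \cite{Ni} and
Johnsen and Kleiman \cite{JK1} up to degree 9. The paper \cite{JK1} also
treats singular and reducible curves. Cotterill \cite{Co1,Co2} settled
degrees 10 and 11. Ballico and Fontanari \cite{BF} proved finiteness of
the smooth curves of degree 12. Up to degree 11 the proofs show that the
incidence variety of smooth curves and quintics is irreducible, and this
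is false from degree 12 on \cite{JK2}. Preprints of Wang, such as
\cite{Wa}, announce the whole conjecture. Recent accounts such as
\cite{De} still treat it as open, and we make no use of these preprints.
We do not prove the conjecture in any degree above 18.

Let $N_e$ be the genus zero Gromov--Witten invariants of $X$. The
instanton numbers $n_e$ of \cite{CDGP} are defined by
$N_e=\sum_{k\mid e}k^{-3}n_{e/k}$.

\begin{cor}\label{count}
If $e\le18$ is not divisible by $5$, then a general quintic threefold
contains exactly $n_e$ rational curves of degree $e$.
\end{cor}

This is new for $e=12,13,14,16,17,18$. Multiples of five have to be
excluded: as Pandharipande observed, double covers of the nodal plane
quintics make $n_{10}$ differ from the number of curves
\cite[\S9.2]{CK}.

The next theorem has no restriction on the degree.

\begin{thm}\label{hyper}
On a very general quintic threefold, every rational curve contained in a
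hyperplane is a line, a conic, a twisted cubic or a six-nodal plane
quintic.
\end{thm}

The last theorem is the main tool. Rational curves of degree $e$ on a
quartic threefold are expected to depend on $e$ parameters. The theorem
says that any excess is smaller than the number of conditions it imposes
on the quartic. The quartics may have any singularities and may be
reducible.

\begin{thm}\label{excess}
Let $4\le e\le18$. Let $\K$ be an irreducible family of pairs $(C,Q)$,
where $Q\subset\PP^4$ is a quartic hypersurface and $C\subset Q$ is a
rational curve of degree $e$ spanning $\PP^4$. Let $\gamma$ be the
codimension of the image of $\K$ in the space $\PP^{69}$ of quartics, and
let $e+x$ be the dimension of a general fiber over this image. If $x>0$,
then
$$x\le(\gamma-1)\,e/18.$$
\end{thm}

Several of our tools come from earlier work. The use of the Hilbert
function of the curve goes back to Katz \cite{Ka}. Controlling families
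of rational curves by the adjoint divisors $K+aH$ is the method of
geometric Manin's conjecture, as in the work of Lehmann and Tanimoto
\cite{LT}, whose irreducibility theorem we also use. One of the two
estimates in lemma \ref{scroll} is an instance of the positivity method
of Clemens, Ein and Voisin \cite{Cl2,Ein,Vo1}. The graded module in
\S\ref{sechyper} is modeled on those used in the infinitesimal study of
Noether--Lefschetz loci \cite{Gr}.

\section{Dominating families}

\subsection{Preliminaries}
Let $V_j$ be the space of forms of degree $j$ on $\PP^4$, so that
$\dim V_4=70$ and $\dim V_5=126$. A subvariety is \emph{nondegenerate} if
it spans $\PP^4$. Let $M_e$ be the space of maps $\PP^1\to\PP^4$ of degree
$e$ that are birational onto their images, modulo reparametrization. It
is smooth and irreducible of dimension $5e+1$. We identify its points
with rational curves.

Write $h_Z$ for the Hilbert function of $Z$. If $Z$ is reduced of pure
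positive dimension and $\Gamma$ is a general hyperplane section, then
\begin{equation}\label{diff}
h_Z(j)-h_Z(j-1)\ge h_\Gamma(j).
\end{equation}
If $Z$ is an integral curve of degree $e$ spanning $\PP^r$, then $\Gamma$
is in uniform position, and Castelnuovo theory \cite[Ch.~3]{Ha} gives
\begin{equation}\label{cast}
\begin{aligned}
h_\Gamma(i+j)&\ge\min\{e,\ h_\Gamma(i)+h_\Gamma(j)-1\},\\
h_\Gamma(j)&\ge\min\{e,\ j(r-1)+1\}.
\end{aligned}
\end{equation}

We take the following facts about a general quintic from
\cite{Ka,JK1,Co1,Co2} and \cite[\S9.2]{CK}. Theorem \ref{main} holds with
11 in place of 17 and 18. Theorem \ref{hyper} holds for curves of degree
at most 5. The normalization of each six-nodal plane quintic has normal
bundle $\OO(-1)^2$.

\subsection{The dimension count}
A \emph{configuration} is a rational curve, or an ordered pair of
distinct rational curves. We view it as a map $f\colon\Sigma\to\PP^4$,
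where $\Sigma$ is $\PP^1$ or the disjoint union of two copies of $\PP^1$.
Put $C=f(\Sigma)$ and $e=\deg C$. On $\Sigma$ we write $\OO(j)$ for
$f^*\OO_{\PP^4}(j)$.

A \emph{dominating family} is an irreducible, locally closed family $\J$
of pairs $(f,X)$, with $X$ a quintic containing $C$, whose projection to
the space $\PP^{125}$ of quintics is dominant. If a constructible
property holds for some configuration on a general quintic, then it holds
for all members of some dominating family.

\begin{lem}\label{transfer}
Let $\J$ be a dominating family. Assume that for its general member, $C$
lies on a quartic, and a general hyperplane section $\Gamma$ of $C$ has
$h_\Gamma(5)=e$. Then the pairs $(f,Q)$, with $f$ a general configuration
occurring in $\J$ and $Q$ any quartic containing $C$, form an irreducible
family of dimension at least $69+e$.
\end{lem}

\begin{proof}
Let $\mathcal H$ be the family of configurations occurring in $\J$, shrunk
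so that $h_C(4)$ and $h_C(5)$ are constant. The fibers of $\J$ over
$\mathcal H$ have dimension at most $125-h_C(5)$, and $\dim\J\ge125$.
Hence $\dim\mathcal H\ge h_C(5)$. The pairs $(f,Q)$ form a projective
bundle over $\mathcal H$, of dimension
$$\dim\mathcal H+69-h_C(4)\ge69+h_C(5)-h_C(4).$$
Now apply \eqref{diff}.
\end{proof}

\subsection{The obstruction functional}
Let $\Phi_j$ be the space of linear functionals on $H^0(\Sigma,\OO(j))$
that vanish on $f^*V_j$. A failure of Clemens' conjecture gives an element
of $\Phi_5$ that cannot be supported on a small divisor.

Let $(f,X)$ be a general member of a dominating family, and let
$\Sigma_1$ be a component of $\Sigma$, of degree $e_1$. We regard sections
over $\Sigma_1$ as sections over $\Sigma$ by extending them by zero.
Consider two situations.
\begin{enumerate}
\item[(a)] $\Sigma=\Sigma_1$ and $H^1(f^*T_X)\ne0$. Put $\Delta=0$.
\item[(b)] $H^1(f^*T_X)=0$, and $f(t_1)=f(t_2)$ for two distinct points
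$t_1\in\Sigma_1$ and $t_2\in\Sigma$. Let $\Delta$ be the part of the
divisor $t_1+t_2$ lying on $\Sigma_1$.
\end{enumerate}
Note that if $H^1(f^*T_X)=0$, then $f^*T_X$ has splitting type $(2,-1,-1)$
on each component, since it has degree 0 and contains $T_{\PP^1}$. So $f$
is then an immersion with normal bundle $\OO_{\PP^1}(-1)^2$.

\begin{lem}\label{phi}
In either situation there is a $\varphi\in\Phi_5$ with the following
property. For every divisor $D\ge\Delta$ on $\Sigma_1$ of degree at most
$e_1+1$, the restriction of $\varphi$ to $H^0(\Sigma_1,\OO(5)(-D))$ is
nonzero.
\end{lem}

\begin{proof}
Let $F$ be the equation of $X$, and consider
$$dF\colon H^0(f^*T_{\PP^4})\to H^0(\Sigma,\OO(5)).$$
Its kernel is $H^0(f^*T_X)$ and its cokernel is $H^1(f^*T_X)$. Let
$T\subset H^0(f^*T_{\PP^4})$ consist of the first order deformations of
$f$ that are tangent to the family. By generic smoothness, every first
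order deformation of $X$ lifts to the family. So $dF(T)\supset f^*V_5$.
Also, $f^*T_{\PP^4}(-1)$ is globally generated. Therefore, for $D$ as in
the statement, every section of $f^*T_{\PP^4}|_D$ extends to $\Sigma_1$.

In case (a), let $\varphi$ be a nonzero functional vanishing on the image
of $dF$. Then $\varphi\in\Phi_5$. The image of $dF$ surjects onto
$H^0(\OO(5)|_D)$, so together with $H^0(\OO(5)(-D))$ it spans
$H^0(\OO(5))$. This gives the assertion.

In case (b), put $p=f(t_1)=f(t_2)$. Choose a covector $\eta$ on
$T_p\PP^4$ that vanishes on the tangent lines of both branches, but not
on the three-dimensional space $T_pX$. Put
$$\mu(v)=\eta\bigl(v(t_1)-v(t_2)\bigr),\qquad v\in H^0(f^*T_{\PP^4}).$$
Since $(f,X)$ is general, we may take $t_1,t_2$ to move with it on a
variety dominating the family. Hence $\mu$ vanishes on $T$. It also
vanishes on $\ker dF=H^0(T_\Sigma)$. So $\mu=\varphi\circ dF$ for some
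$\varphi$, and $\varphi\in\Phi_5$.

Choose a section of $f^*T_X|_D$ that is supported at $t_1$ and whose
value there is not in $\ker\eta$. Extend it to a section $v$ of
$f^*T_{\PP^4}$ over $\Sigma_1$. Then $dF(v)$ vanishes on $D$, while
$\varphi(dF(v))=\eta(v(t_1))\ne0$.
\end{proof}

\begin{cor}\label{five}
In either situation, if $f(\Sigma_1)$ is nondegenerate, then
$\dim\Phi_4\ge5$.
\end{cor}

\begin{proof}
For $\ell\in V_1$, the functional $\ell\varphi\colon u\mapsto\varphi(\ell u)$
lies in $\Phi_4$. Suppose that $\dim\Phi_4\le4$.

In case (a), we have $\ell\varphi=0$ for some $\ell\ne0$. The divisor of
$\ell$ then contradicts lemma \ref{phi}.

In case (b), $\Phi_4$ contains the nonzero functional
$\varphi_0\colon u\mapsto u(t_1)-u(t_2)$. So there are independent linear
forms $\ell_1,\ell_2$ with $\ell_i\varphi\in\CC\varphi_0$. Their common
zero divisor $B$ on $\Sigma_1$ has degree at most $e_1-1$. The functional
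$\varphi$ vanishes on
$$\langle\ell_1,\ell_2\rangle\cdot H^0(\Sigma_1,\OO(4)(-\Delta))
=H^0(\Sigma_1,\OO(5)(-\Delta-B)),$$
where the equality is the base point free pencil trick. Since
$\deg(\Delta+B)\le e_1+1$, this contradicts lemma \ref{phi}.
\end{proof}

\section{Curves in a hyperplane}\label{sechyper}

\begin{prop}\label{surfaces}
Let $\B$ be an irreducible family of quintic surfaces in $\PP^3$ whose
general member contains a rational curve of degree $e\ge5$ spanning
$\PP^3$. Then $\B$ has codimension at least $5$ among all quintic
surfaces.
\end{prop}

\begin{proof}
Suppose that the codimension is $\gamma\le4$. Quintics realize all
5-jets at a point. A singularity that is not of type $A_1,\dots,A_4$ or
$D_4$ imposes at least 8 conditions on the 5-jet, and hence at least 5 on
the surface. So a general member $S=\{F=0\}$ of $\B$ has only rational
double points. These have no moduli, so the family is locally
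analytically trivial over a dense open subset of $\B$.

\emph{The obstruction module.}
Let $f\colon\PP^1\to S$ parametrize the curve $C$, where $(f,S)$ is a
general member of an irreducible family of pairs dominating $\B$. Write
$E(j)$ for $E\otimes f^*\OO(j)$. Let $\pi\colon\tilde S\to S$ be the
minimal resolution, and let $g\colon\PP^1\to\tilde S$ be the lift of $f$.
Let $N$ be the quotient of $g^*T_{\tilde S}$ by the saturation of
$T_{\PP^1}$. Since $K_{\tilde S}=\pi^*\OO(1)$, the line bundle $N$ has
degree at most $-e-2$. Vector fields on $S$ lift to $\tilde S$ \cite{BW},
so there is a natural map $T_S\to f_*N$.

Let $J\subset\OO_S$ be the Jacobian ideal. There is an exact sequence
$$0\to T_S\to T_{\PP^3}|_S\xrightarrow{\ dF\ }J(5)\to0.$$
Let $\mathfrak a_j$ be the space of forms of degree $j$ on $\PP^3$ that
vanish on the subscheme defined by $J$. Its codimension $\tau_j$ is a
nondecreasing function of $j$. The connecting homomorphism gives maps
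$$\theta_j\colon\mathfrak a_j\to H^1(S,T_S(j-5))\to H^1(\PP^1,N(j-5))$$
that commute with multiplication by forms. Let $A_j$ be the image of
$\theta_j$.

By local triviality, a quintic form $G$ tangent to $\B$ lies in
$\mathfrak a_5$. Moreover, $\theta_5(G)$ is, up to sign, the image of the
Kodaira--Spencer class of the family of minimal resolutions. The map $g$
deforms with this family, so $\theta_5(G)=0$. Thus
\begin{equation}\label{A5}
\dim A_5\le\gamma-\tau_5\le4-\tau_5.
\end{equation}

Next, let $N'$ be the quotient of $f^*T_{\PP^3}$ by the saturation of
$T_{\PP^1}$. There are maps $N\to N'\xrightarrow{dF}f^*\OO(5)$ with zero
composite. Suppose that $\theta_2(P)=0$. Local lifts of $P$ to
$T_{\PP^3}(-3)|_S$ give local sections of $N'(-3)$. After correction by
local sections of $N(-3)$, they glue to a global section $v$ with
$dF(v)=f^*P$. But $N'(-1)$ is globally generated, of rank 2 and degree at
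most $2e-2$. So $H^0(N'(-3))=0$, and $P$ vanishes on $C$. Since $C$ lies
on at most one quadric, we get
\begin{equation}\label{A2}
\dim A_2\ge9-\tau_2.
\end{equation}

\emph{Multiplication by a linear form.}
Let $\ell$ be a general linear form and $\Gamma$ its divisor on $\PP^1$,
which we identify with a general plane section of $C$. Let $K_j$ be the
kernel of $\ell\colon A_j\to A_{j+1}$. For $j\le5$ we have
$H^0(N(j-4))=0$, and therefore
$$K_j\subset H^0(N(j-4)|_\Gamma)\simeq\CC^\Gamma.$$
A linear form maps $K_j$ to $K_{j+1}$, and for $j\le4$ it does so by
pointwise multiplication on $\Gamma$. Using a form with no zero on
$\Gamma$, we see that
$$\dim K_2\le\dim K_3\le\dim K_4\le\dim K_5\le\dim A_5.$$

We claim that $K_3=0$. Suppose not. The variety of pairs $(\ell,t)$ with
$\ell(f(t))=0$ is irreducible. On a dense open subset of it, some vector
of $K_3$ is nonzero at $t$. For general $\ell$ this is then true for every
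$t\in\Gamma$, so $K_3$ contains a vector with no zero coordinate.
Multiplying this vector by quadrics and using \eqref{cast}, we get
$\dim K_5\ge h_\Gamma(2)\ge5$. This contradicts \eqref{A5}.

Hence $K_2=K_3=0$, and
$$\dim A_2\le\dim A_4\le\dim A_5+\dim K_4\le2\dim A_5.$$
By \eqref{A5} and \eqref{A2}, we obtain $9-\tau_2\le8-2\tau_5$. This is
impossible, since $\tau_2\le\tau_5$.
\end{proof}

\begin{proof}[Proof of theorem \ref{hyper}]
We may assume that the curve has degree $e\ge6$. A smooth quintic
threefold contains no plane, so the curve is not planar. By proposition
\ref{surfaces}, the quintics containing such a curve in a fixed
hyperplane have codimension at least 5. The hyperplane depends on only 4
parameters.
\end{proof}

\section{Rational curves on quartic threefolds}

\subsection{Varieties swept out by large families}
Let $\F\subset M_e$ be an irreducible family of nondegenerate curves that
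sweeps out a variety $Z$ of dimension at least 2. Let $\tilde Z\to Z$ be a
resolution, $K$ its canonical class and $H$ the pullback of the
hyperplane class. A general curve $C$ of $\F$ lifts to $\tilde Z$ and
passes through a general point. So it is free, and it meets every
effective divisor nonnegatively \cite[II.3]{Ko}. Thus
\begin{equation}\label{free}
\begin{aligned}
&\dim\F\le-K\cdot C+\dim Z-3,\\
&-K\cdot C\le ae\quad\text{if $K+aH$ is effective.}
\end{aligned}
\end{equation}
Let $g$ be the geometric genus of a general curve section of $Z$. We use
the classification of varieties of minimal degree \cite{EH}.

\begin{lem}\label{dim2}
Suppose that $Z$ is a surface of degree $b$ and that $\dim\F\ge e$. Then
$Z$ is a birational projection of a rational normal scroll (possibly a
cone) or of the Veronese surface, of the same degree $b$. Moreover
$\dim\F\le2e-b+1$.
\end{lem}

\begin{proof}
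We have $-K\cdot C\ge e+1$. So $C$ is very free, $\tilde Z$ is rational,
and $K+H$ is not effective. On a rational surface $h^0(K+H)=g$, so $g=0$.
Hence $h^0(H)=b+2$, and $|H|$ maps $\tilde Z$ birationally onto a surface
of minimal degree.

In the scroll case, take for $\tilde Z$ a Hirzebruch surface with ruling
$R$. Then $-K=2H-(b-2)R$ and $R\cdot C\ge1$, so $\dim\F\le2e-b+1$. In the
Veronese case $b=4$ and $e\ge4$, and $\dim\F\le\frac32e-1\le2e-3$.
\end{proof}

\begin{lem}\label{dim3}
Suppose that $Z$ is a hypersurface of degree $s$, where $2\le s\le4$.
\begin{enumerate}
\item In all cases $\dim\F\le3e$.
\item If $g>0$, then $\dim\F\le2e$.
\item If $s=4$ and $Z$ is normal with canonical singularities, then
$\dim\F\le e$.
\end{enumerate}
The integral hypersurfaces of degree $s$ with $g=0$ depend on at most
$5s+11$ parameters.
\end{lem}

\begin{proof}
Let $D\subset S\subset\tilde Z$ be general curve and surface sections. By
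Kawamata--Viehweg vanishing,
$q:=h^1(\OO_{\tilde Z})=h^1(\OO_S)\le g$, and
$$h^0(K+3H)\ge h^0(K_D+H)=g-1+s,\qquad
h^0(K+2H)\ge h^0(K_S+H)\ge g-q.$$
With \eqref{free} this gives (1), and also (2) when $q=0$. If $q>0$, the
curves lie in the fibers of the Albanese map. Either these fibers are
curves, and $\dim\F\le2$, or they are surfaces moving in one parameter,
and $\dim\F\le1+(2e-2)$ by lemma \ref{dim2}. In case (3) the canonical
class of $Z$ is $-H$, so $K+H$ is effective.

If $g=0$, then $q=0$ and $h^0(H)=s+3$. So $Z$ is a birational projection
of a threefold of minimal degree in $\PP^{s+2}$. Up to projective
equivalence there are finitely many of these, and each has a projective
automorphism group of dimension at least 3. The projection depends on
$5(s+3)-1$ parameters, which leaves at most $5s+11$ for $Z$.
\end{proof}

\subsection{Quartics containing a scroll}
Let $Z\subset\PP^4$ be an integral surface and $\Gamma$ a general plane
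section. Applying \eqref{diff} twice gives
\begin{equation}\label{hZ}
h_Z(4)\ge\sum_{i=0}^4(5-i)\,h_\Gamma(i).
\end{equation}

\begin{lem}\label{scroll}
Let $\B\subset\PP^{69}$ be irreducible of codimension $\gamma$. Suppose
that its general member $Q$ is integral and contains a nondegenerate
surface $Z$ of degree $b$ of the kind described in lemma \ref{dim2}. Then
$\gamma\ge20-b$.
\end{lem}

\begin{proof}
By \eqref{hZ} and \eqref{cast}, for $b=3,4,5,6,7,8$ we have
$$h_Z(4)\ge35,\ 41,\ 47,\ 50,\ 53,\ 54$$
respectively. If $b\ge9$, a general hyperplane section $D$ of $Z$ lies on
an integral quartic surface, and hence on no quadric. Then $h_D(2)=10$,
$h_D(3)\ge17$ and $h_D(4)\ge26$, so that $h_Z(4)\ge58$.

Projected Veronese surfaces depend on $29-8=21$ parameters, so in that
case $\gamma\ge41-21=20$. We may therefore assume that $Z$ is swept out by
the lines of a map $\rho\colon\PP^1\to G$ of degree $b$, birational onto
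its image, where $G$ is the Grassmannian of lines. The linear forms
vanishing on these lines form a subbundle
$$E=\OO(-a_1)\oplus\OO(-a_2)\oplus\OO(-m)\subset V_1\otimes\OO_{\PP^1},$$
with $0\le a_1\le a_2\le m$ and $a_1+a_2+m=b$. We may assume that this
splitting type is constant on an irreducible family of pairs $(\rho,Q)$
dominating $\B$. We give two estimates for $\gamma$.

\emph{First estimate.}
Put $\epsilon=h^1(\End E)$. Then $\epsilon\ge0$ and
$\epsilon\ge(m-a_1-1)+(m-a_2-1)=3m-b-2$. The scrolls with the given $E$
depend on at most
$$h^0(E^\vee\otimes V_1)-h^0(\End E)-3=5b+3-\epsilon$$
parameters. Hence
\begin{equation}\label{est1}
\gamma\ge h_Z(4)-5b-3+\max\{0,\ 3m-b-2\}.
\end{equation}

\emph{Second estimate.}
Let $\mathcal M$ be the bundle on $G$ whose fiber at a line is the space
of quartic forms vanishing on it. Its total space $Y\subset G\times V_4$
is smooth of dimension 71. The equation of $Q$ lifts $\rho$ to a map
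$\tilde\rho\colon\PP^1\to Y$, and there is an exact sequence
$$0\to\rho^*\mathcal M\to\tilde\rho^*T_Y\to\rho^*T_G\to0.$$
Here $\deg\rho^*\mathcal M=-10b$ and $\deg\rho^*T_G=5b$. The bundle
$\rho^*\mathcal M$ is a quotient of $V_3\otimes E$, and $T_G$ is globally
generated. So $\tilde\rho^*T_Y$ has degree $-5b$, and all its summands
have degree at least $-m$.

By generic smoothness, $\tilde\rho$ deforms along each of the $70-\gamma$
tangent directions to the affine cone over $\B$. These deformations and
the differential of $\tilde\rho$ give a map
$$\OO_{\PP^1}^{70-\gamma}\oplus T_{\PP^1}\to\tilde\rho^*T_Y.$$
Composing with the projection to $V_4\otimes\OO_{\PP^1}$ shows that this
map of sheaves is injective. Its cokernel, modulo torsion, has rank
$\gamma$ and degree at most $-5b-2$. The summands of this quotient also
have degree at least $-m$. Therefore
\begin{equation}\label{est2}
\gamma\,m\ge5b+2.
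\end{equation}

For $b=3,\dots,7$, the estimate \eqref{est1} gives
$\gamma\ge17,18,19,17,15$ respectively. For $b\ge14$, the estimate
\eqref{est2} gives $\gamma\ge6$, because $m\le b$. In the remaining cases
we compare $m$ with the number $m_0$ in the following table.
\begin{center}
\begin{tabular}{|l|c|c|c|c|c|c|}\hline
$b$&8&9&10&11&12&13\\ \hline
$m_0$&4&4&6&8&9&11\\ \hline
bound from \eqref{est1} if $m\ge m_0$&13&11&11&11&8&8\\ \hline
bound from \eqref{est2} if $m<m_0$&14&16&11&9&8&7\\ \hline
\end{tabular}
\end{center}
Each bound is at least $20-b$.
\end{proof}

\subsection{Quartics with bad singularities}

\begin{lem}\label{noncan}
The quartic threefolds that are not normal with canonical singularities
lie in a subset of $\PP^{69}$ of codimension at least $19$.
\end{lem}

\begin{proof}
Reducible and nonreduced quartics have codimension at least 31. Those
singular along a plane have codimension $35-6=29$. Consider a family whose
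general member is singular along an integral surface $Z$ of degree at
least 2. Differentiating $Q_t(p_t)=0$ at a moving singular point shows
that the forms tangent to the family vanish on $Z$. So the codimension is
at least $h_Z(4)$, which is at least 25 by \eqref{hZ}.

Now let $Q$ be normal. We use three standard facts \cite{El},
\cite[Ch.~5]{KM}. A hypersurface singularity is canonical if and only if
it is rational. Small deformations of rational singularities are
rational. A threefold point is canonical if some hyperplane section
through it is a rational double point. A general hyperplane section
through a point of a normal threefold hypersurface has an isolated
singularity there. In particular, a double point whose quadratic part has
rank at least 2 is canonical.

Suppose that $p\in Q$ is not canonical. Write the equation of $Q$ in
affine coordinates centered at $p$ as $q_2+q_3+q_4$. Since $p$ depends on
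4 parameters, it suffices to find 23 conditions for fixed $p$.

\emph{Multiplicity $2$.} The form $q_2$ has rank one, so we have $5+6=11$
conditions. Take coordinates $x,y,z,w$ with $q_2=x^2$, and complete the
square. The equation becomes $x^2+\psi_3+\psi_4+\cdots$, where $\psi_i$ is
a form of degree $i$ in $y,z,w$. The pair $(\psi_3,\psi_4)$ is arbitrary:
we have $\psi_3=q_3|_{x=0}$, and $\psi_4$ differs from $q_4|_{x=0}$ by a
term depending only on $q_3$.

If $\psi_3$ is not a cube, a general hyperplane section is of type $D_n$.
Suppose $\psi_3$ is a nonzero cube, say $y^3$, which is 7 conditions. Then
a general section is of type $E_6$ unless $\psi_4(0,z,w)=0$, which is 5
more. Suppose finally that $\psi_3=0$, which is 10 conditions. Then the
singularity is a deformation of the weighted cone $x^2+\psi_4=0$. If the
plane quartic $\psi_4=0$ has at worst nodes, this is a cone over a del
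Pezzo surface with at worst nodes, and it is rational. So we get 2 more
conditions. In both cases the total is 23.

\emph{Multiplicity $3$.} This is 15 conditions. The blowup of $p$ is
crepant, with local equation $q_3(y)+w\,q_4(y)=0$, where $y\in\PP^3$ and
$w=0$ defines the exceptional divisor. It is normal, since $q_3$ and $q_4$
are coprime. So it has a noncanonical point $(y,0)$, where the quadratic
part has rank at most one. Then $q_3$ and $q_4$ are both singular at $y$,
and the quadratic part of $q_3$ at $y$ has rank at most one. These are
$4+4+3$ conditions, and $y$ depends on 3 parameters. The total is 23.

\emph{Multiplicity $4$.} This is 35 conditions.
\end{proof}

\begin{proof}[Proof of theorem \ref{excess}]
Let $\F$ be a component of a general fiber of $\K$, lying over the
quartic $Q$. It has dimension $e+x>e$ and sweeps out a variety
$Z\subset Q$. There are finitely many possibilities for the numerical
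invariants used below, so we may assume that they do not depend on $Q$.

Suppose that $Z$ is a surface of degree $b$. By lemma \ref{dim2},
$$x\le e-(b-1)\le e-(b-1)\,e/18=(19-b)\,e/18.$$
If $Q$ is integral, then $\gamma\ge20-b$ by lemma \ref{scroll}. Otherwise
$\gamma\ge31$. In both cases the theorem follows.

Suppose that $Z$ is a component of $Q$, of degree $s\ge2$. If $g>0$, then
$x\le e$ by lemma \ref{dim3}(2). Since $x>0$, lemmas \ref{dim3}(3) and
\ref{noncan} give $\gamma\ge19$, as required. If $g=0$, then $x\le2e$. For
$s=2,3,4$, the quartic $Q$ depends on at most $14+14$, $26+4$ and $31$
parameters respectively. So $\gamma\ge38$, and again the theorem follows.
\end{proof}

\subsection{The general quartic}
Let $M_e(Q)\subset M_e$ be the locus of curves on $Q$. We use the
following theorem of Lehmann and Tanimoto \cite{LT}: \emph{if $Q$ is a
general quartic threefold and $e\ge2$, then $M_e(Q)$ is irreducible of
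dimension $e$, and its general member is free.}

\begin{prop}\label{dom}
Let $\K$ be an irreducible family of pairs $(f,Q)$, where $f$ is a
configuration of total degree $e\le18$ with nondegenerate components, and
$Q$ is a quartic containing it. Suppose that $\dim\K\ge69+e$. Then
$\dim\K=69+e$ and $\K$ dominates $\PP^{69}$. Its fiber over a general $Q$
is dense in $M_e(Q)$ if $f$ is a single curve, and in
$M_{e_1}(Q)\times M_{e_2}(Q)$ if $f$ is a pair of degrees $e_1,e_2$.
\end{prop}

\begin{proof}
Let $\gamma$ be the codimension of the image of $\K$. Retaining only the
$i$-th curve, we get a family with the same image and with general fiber
of some dimension $e_i+x_i$. Then
$$69+e\le\dim\K\le69-\gamma+e+\sum x_i.$$
If some $x_i$ is positive, theorem \ref{excess} gives
$\sum x_i\le(\gamma-1)e/18<\gamma$, a contradiction. So $\gamma=0$ and all
$x_i$ are zero. The last assertion follows from irreducibility.
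\end{proof}

\begin{prop}\label{maxrank}
Let $4\le e\le18$, and let $C$ be a general member of $M_e(Q)$ for a
general quartic $Q$. Then $h_C(4)=\min\{4e+1,\ 69\}$. If $e\le17$, then
$C$ is a general member of $M_e$.
\end{prop}

\begin{proof}
Let $e\le17$. A general $C\in M_e$ is nondegenerate and has
$h_C(4)\le4e+1\le69$. The pairs $(C,Q)$ with $C$ general in $M_e$ form an
irreducible family of dimension $5e+70-h_C(4)\ge69+e$. Proposition
\ref{dom} gives both assertions.

For $e=18$, let $C'$ be general in $M_{17}(Q)$. It is free, and
$h_{C'}(4)=69$. The lines on $Q$ have normal bundle $\OO\oplus\OO(-1)$
\cite{BV}. They sweep out an ample divisor, so one of them meets $C'$.
Gluing this line to $C'$ at one point gives a stable map $f$ of genus 0
and degree 18 with $H^1(f^*T_Q)=0$. It therefore deforms to members of
$M_{18}(Q)$. For these, $h_C(4)\ge69$ by semicontinuity, and equality
holds because $C\subset Q$.
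\end{proof}

\section{Rational curves on the quintic}

We now prove theorem \ref{main}. By theorem \ref{hyper}, the degenerate
curves on a general quintic are among those already understood, and they
have degree at most 5.

\subsection{Irreducible curves}
Let $(f,X)$ be a general member of a dominating family of nondegenerate
rational curves $C$ of degree $e\le18$.

\begin{lem}\label{indep}
A general hyperplane section $\Gamma$ of $C$ has $h_\Gamma(5)=e$.
\end{lem}

\begin{proof}
By \eqref{cast}, we have $h_\Gamma(5)\ge\min\{e,16\}$. If
$h_\Gamma(2)\ge8$, then $h_\Gamma(5)\ge\min\{e,18\}$. So we may assume that
$e\ge17$ and $h_\Gamma(2)=7$. By Castelnuovo's lemma \cite[Ch.~3]{Ha},
$\Gamma$ lies on a twisted cubic. This cubic meets $X$ in more than 15
points, so it lies on $X$. Thus $X$ contains a twisted cubic in a general
hyperplane. But $X$ contains only finitely many twisted cubics.
\end{proof}

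Suppose that $C$ is not a smooth curve with normal bundle $\OO(-1)^2$.
Then we are in situation (a) or (b) of lemma \ref{phi}. By corollary
\ref{five},
\begin{equation}\label{small}
h_C(4)\le4e-4\le68.
\end{equation}
In particular $C$ lies on a quartic. By lemmas \ref{indep} and
\ref{transfer} and proposition \ref{dom}, $C$ is a general curve of degree
$e$ on a general quartic. Then $h_C(4)=\min\{4e+1,69\}$ by proposition
\ref{maxrank}, contradicting \eqref{small}.

So all nondegenerate rational curves of degree at most 18 on a general
quintic are smooth with normal bundle $\OO(-1)^2$. Being rigid, they are
finite in number. This proves theorem \ref{main}(1).

If $e\le17$, every rational curve of degree $e$ lies on a quartic. The
same chain of implications therefore applies to any dominating family of
nondegenerate curves, and gives:
\begin{equation}\label{generic}
\text{$C$ is general in $M_e$, and $h_C(4)=4e+1$.}
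\end{equation}
It follows that $h_C(5)=5e+1$. The pairs $(C,X)$ with $h_C(5)=5e+1$ form a
projective bundle over an open subset of $M_e$. This bundle is irreducible
of dimension 125, so its closure is the closure of every dominating family
of nondegenerate curves. This proves theorem \ref{main}(3).

\subsection{Pairs of curves}
Suppose that there is a dominating family of pairs of intersecting curves
$C_1,C_2$, of degrees $e_1+e_2=e\le18$. By what we have proved,
$H^1(f^*T_X)=0$, so its general member is in situation (b). If both
curves are degenerate, then $e\le10$, and this case is excluded by the
known results.

Suppose that $C_1$ is nondegenerate and that $C_2$ lies in a hyperplane
$\ell=0$. Let $\varphi$ be as in lemma \ref{phi}. It vanishes on
$f^*(\ell\,V_4)$, and these sections are zero on the second component. By
\eqref{generic}, they make up all of $H^0(\Sigma_1,\OO(5)(-D))$, where
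$D\ge t_1$ is the divisor of $\ell$ on $\Sigma_1$. This contradicts lemma
\ref{phi}.

Finally suppose that both curves are nondegenerate, with $e_1\le e_2$.
Corollary \ref{five} gives $h_C(4)\le(4e+2)-5\le69$, so $C=C_1\cup C_2$
lies on a quartic. Let $\Gamma=\Gamma_1\cup\Gamma_2$ be its section by a
general hyperplane $H$. We claim that $h_\Gamma(5)=e$.

By Lagrange interpolation, $e_i$ general points of a hyperplane are the
section of a rational curve of degree $e_i$. So by \eqref{generic}, each
$\Gamma_i$ separately is a general set of $e_i$ points in $H$. Note that
$e_1\le9$ and $e_2\le14$. It suffices to find a form of some degree $j$
that vanishes on $\Gamma_1$ and at no point of $\Gamma_2$, such that
$\Gamma_2$ imposes independent conditions in degree $5-j$.

If $e_2\le10$, take $j=3$. This is possible because $\Gamma_1$ imposes
independent conditions on quadrics, and so is cut out by cubics. If
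$e_2\ge11$, take $j=2$. Here $\Gamma_1$ lies on a quadric and $\Gamma_2$
does not. So some point of $\Gamma_2$ is outside the base locus of the
quadrics through $\Gamma_1$. The variety of pairs $(H,p)$ with
$p\in C_2\cap H$ is irreducible, so the same is true of every point of
$\Gamma_2$. This proves the claim.

By lemma \ref{transfer} and proposition \ref{dom}, a general pair in
$M_{e_1}(Q)\times M_{e_2}(Q)$ intersects, where $Q$ is a general quartic.
But a general deformation of a free curve on a threefold avoids any given
curve \cite[II.3.7]{Ko}. This contradiction proves theorem \ref{main}(2).

\subsection{Instanton numbers}
Let $e\le18$ be prime to 5. By theorem \ref{main}(2), the image of a genus
zero stable map of degree $e$ to $X$ is a single rational curve. Its
degree divides $e$, so it is not a plane quintic. It is therefore smooth,
with normal bundle $\OO(-1)^2$. The $k$-fold covers of such a curve
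contribute $k^{-3}$ to the Gromov--Witten invariant \cite{AM,Vo2}. Thus
the numbers of rational curves, in the degrees dividing $e$, satisfy the
equations that define the instanton numbers. This proves corollary
\ref{count}.

\section{Discussion}

The number 18 enters the proof at two separate places. The first is the
existence of a quartic. Corollary \ref{five} holds in every degree, but
the resulting inequality $h_C(4)\le4e-4$ forces $C$ onto a quartic only
for $e\le18$. The second is theorem \ref{excess}. The pairs $(C,Q)$, where
$C$ is a section of a cubic scroll contained in $Q$, depend on $2e+50$
parameters, and this reaches the critical value $69+e$ at $e=19$.

The second obstacle looks the less serious one, since it comes from
explicit families that can be examined separately. The first calls for
another idea. For $19\le e\le24$ the general curve in $M_e$ still lies on
a quintic, and Johnsen and Kleiman \cite{JK2} expect these curves to
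account for all the smooth ones on a general quintic. Theorem
\ref{main}(3) confirms the corresponding statement up to degree 17. To
continue, one would have to show that the curves lying on no quartic and
having $h_C(5)=5e+1-k$, with $k>0$, have codimension greater than $k$ in
$M_e$.

Lemmas \ref{transfer} and \ref{phi} use little that is special to the
quintic. For the complete intersections of types $(2,4)$, $(3,3)$ and
$(2,2,3)$ considered in \cite{ES}, the Fano threefolds of types $(2,3)$
and $(2,2,2)$ are natural substitutes for the quartic. We have not worked
out the analogue of theorem \ref{excess} in these cases.

\end{document}
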